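\documentclass[11pt]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amsthm,amssymb,mathtools,enumerate,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheoremstyle{citing}{}{}{\itshape}{}{\bfseries}{\textbf{.}}{.5em}{\thmnote{#3}}
\theoremstyle{citing}
\newtheorem*{custom}{}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cK}{\mathcal{K}}
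\newcommand{\cT}{\mathcal{T}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\ctr}{\mathbin{\lrcorner}}
\DeclareMathOperator{\dlog}{dlog}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\Bl}{Bl}
\DeclareMathOperator{\Trop}{Trop}

\title[The Strong Monodromy Conjecture for Arrangements]{The Strong Monodromy Conjecture for Arrangements of Subvarieties and for Sch\"on Varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Monodromy Conjecture, Bernstein--Sato polynomial, motivic zeta function, subspace arrangement, very affine variety.}

\begin{document}

\begin{abstract}
We prove the Strong Monodromy Conjecture, including the bound on the orders of the poles, for every ideal whose blow-up has a toroidal log canonical model. We construct such models by means of a logarithmic Gauss map. This settles the conjecture, in every dimension, for products of ideals of smooth subvarieties with smooth intersections and for monomials with positive exponents on smooth affine varieties whose very affine part is sch\"on.
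\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection*{Poles and roots}
Let $\fa$ be a non-zero ideal on a smooth complex variety $X$. Its topological and motivic zeta functions \cite{DL92,DL98,VZ} are rational functions that are computed from a log resolution. Its Bernstein--Sato polynomial $b_\fa(s)$, introduced in \cite{BMS}, is defined by a differential equation. The {\em Strong Monodromy Conjecture} of Igusa and Denef--Loeser predicts that every pole of the zeta functions is a root of $b_\fa$. Its sharp form adds that the order of the pole is at most the multiplicity of the root. We refer to \cite{VV} for the problem for ideals and to \cite{Blanco} for the sharp form.

The conjecture holds for plane curves by work of Loeser \cite{Loe88} and Blanco \cite{Blanco}. Poles are also known to be roots for monomial ideals \cite{HMY} and, for functions, if their order is at least $\dim X-1$ \cite{Esterov}. For hyperplane arrangements, Budur--Musta\c{t}\u{a}--Teitler \cite{BMT} reduced this statement to the {\em $n/d$-conjecture}, which was recently proven by Davis--Yang \cite{DY} and by Wu \cite{Wu}. We treat arrangements whose members are arbitrary smooth subvarieties with smooth intersections, and we obtain the sharp form of the conjecture.

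\subsection*{Toroidal log canonical models}
Denote by $\widetilde X$ the blow-up of $\fa$ and by $U$ the complement of $V(\fa)$. We say that $\fa$ has a {\em toroidal log canonical model} if $\widetilde X$ can be modified outside $U$ to a toroidal embedding $U\subseteq Y$ whose log canonical divisor is ample over $\widetilde X$; see Definition~\ref{def model}. Write $\mult(s_0)\geq 0$ for the multiplicity of $s_0$ as a root of $b_\fa$. The following is our main result.

\begin{custom}[Theorem~\ref{thm main}]
Assume that $\fa$ has a toroidal log canonical model, and let $B\subseteq X$ be locally closed. Then $b_\fa(s)Z^{\rm top}_{B}(s)$ is a polynomial. For every sufficiently divisible integer $M>0$, so is
$$Z^{\rm mot}_{B}(T)\cdot\prod_{s_0}\left(1-\LL^{Ms_0}T^M\right)^{\mult(s_0)}.$$
\end{custom}

The closest earlier work is that of Budur--Shi--Zuo \cite{BSZ}, who show that the log canonical modification of a function yields roots of its Bernstein--Sato polynomial. We claim no novelty for the root attached to a single divisor of the model of a principal ideal. Our argument works over the singular variety $\widetilde X$, and it obtains roots of multiplicity at least $k$ from strata of codimension $k$. In Section~\ref{section example}, we explain why the usual passage from an ideal to a function does not reduce our result to theirs.

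Several ingredients of the proof have a history. Taking the direct image of the functional equation from a resolution is due to Kashiwara \cite{Kas}. Roots are detected by residues of $f^s\omega$ in \cite{Loe88,Loe90,BV}, and by iterated residues and Green's formula in \cite{Tan}. The double complex in Subsection~\ref{subsection mult} is an analogue of the one used by Steenbrink \cite{Ste} to describe the logarithm of the monodromy.

\subsection*{Arrangements and sch\"on varieties}
In Section~\ref{section applications}, we show that a toroidal log canonical model exists if logarithmic differentials of functions generate the logarithmic cotangent bundle of a resolution, locally over $\widetilde X$. This rests on a theorem of Bergner \cite{Bergner}. The first application concerns {\em arrangements of subvarieties}. These are finite families of smooth closed subvarieties $L_l\subsetneq X$ all of whose scheme-theoretic intersections are smooth.

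\begin{custom}[Theorem~\ref{thm arrangement}]
Let $I_1,\dots,I_q$ be the ideals of an arrangement of subvarieties and let $A\subseteq\ZZ_{>0}^q$ be finite and non-empty. Then Theorem~\ref{thm main} applies to $\fa=\sum_{m\in A}I_1^{m_1}\cdots I_q^{m_q}$.
\end{custom}

For linear subspaces, Theorem~\ref{thm nd} lists explicit roots. It extends the $n/d$-conjecture to subspaces of arbitrary codimension. The second application concerns the sch\"on very affine varieties of Tevelev \cite{Tev}.

\begin{custom}[Theorem~\ref{thm schoen}]
Let $X\subseteq\CC^p$ be a smooth closed subvariety such that $X\cap(\CC^*)^p$ is non-empty and sch\"on. Then Theorem~\ref{thm main} applies to every non-zero ideal on $X$ generated by monomials with exponents in $\ZZ_{>0}^p$.
\end{custom}

In this setting, Sattelberger--van der Veer \cite{SV} related slopes of the Bernstein--Sato ideal of the coordinates to rays of the tropical variety. We use their log resolution.

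\medskip
We do not prove the conjecture for arbitrary ideals. In particular, our results concern the product ideal of an arrangement. In codimension at least two, this can differ from the radical ideal of the union, which we do not treat.

\subsection*{Notation and conventions}
All varieties are complex and irreducible. Throughout, $X$ is smooth of dimension $n$. A {\em model} of $\fa$ is a normal variety $Y$ with a proper morphism $Y\to\widetilde X$ that is an isomorphism over $U$. We write $\mu\colon Y\to X$ for the induced map and $E\coloneqq Y\setminus U$ for the reduced boundary divisor. A {\em log resolution} is a smooth model whose boundary has simple normal crossings (SNC). We denote by $\mathcal M$ the Grothendieck ring of varieties localized at the class $\LL$ of the affine line. The polynomial $b_\fa$ is not shifted, so that $b_\fa=s+c$ for the ideal of a smooth subvariety of codimension $c$. Its roots are negative rational numbers \cite{BMS}.

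\section{Zeta functions of toroidal models}\label{section zeta}
In this section, we bound the orders of the poles in terms of the cones of a toroidal model.

Take a log resolution and write $\fa\cO_Y=\cO_Y(-\sum N_iE_i)$ and $K_{Y/X}+E=\sum\nu_iE_i$. Let $E_I^\circ$ be the set of points that lie on exactly those $E_i$ with $i\in I$. For $B\subseteq X$ locally closed, the {\em motivic} and the {\em topological zeta function} are
\begin{align*}
Z^{\rm mot}_B(T)&\coloneqq\LL^{-n}\sum_I\left[E_I^\circ\cap\mu^{-1}B\right]\prod_{i\in I}\frac{(\LL-1)\LL^{-\nu_i}T^{N_i}}{1-\LL^{-\nu_i}T^{N_i}}\in\mathcal M[[T]],\\
Z^{\rm top}_B(s)&\coloneqq\sum_I\chi\left(E_I^\circ\cap\mu^{-1}B\right)\prod_{i\in I}\frac1{N_is+\nu_i}\in\QQ(s).
\end{align*}
They do not depend on the resolution \cite{DL92,DL98,VZ}.

\begin{definition}\label{def model}
A model $Y$ is {\em toroidal} if $U\subseteq Y$ is a toroidal embedding without self-intersection. This means that the pair is locally analytically isomorphic to a toric variety with its torus, and that the irreducible components of $E$ are normal. It is a {\em toroidal log canonical model} if in addition $K_Y+E$ is ample over $\widetilde X$.
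\end{definition}

A toroidal log canonical model is the relative Proj of the algebra of logarithmic pluricanonical forms. It is therefore unique, and its existence is a local question on~$X$.

We recall the standard properties of a toroidal model; see \cite[Chapter II]{KKMS}.
\begin{enumerate}[(T1)]
\item The variety $Y$ is a disjoint union of smooth strata $E_\sigma^\circ$ of codimension $\dim\sigma$, indexed by the cones $\sigma$ of a rational cone complex. The closure $E_\sigma$ is toroidal with boundary $D_\sigma\coloneqq E_\sigma\setminus E_\sigma^\circ$. In particular, it has rational singularities and is Cohen--Macaulay. The faces of a cone $\tau$ correspond to the $E_\sigma$ that contain $E_\tau$. The zero cone corresponds to $Y$.
\item A Cartier divisor supported on $E$ defines an integral linear function on each cone. We denote by $N$ and $\nu$ the functions of the divisor of $\fa\cO_Y$ and of $K_{Y/X}+E$. The function $N$ is positive away from the origin.
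\item The sheaf $\Omega^1_Y(\log E)$ is locally free. Its dual $\cT$ fits into exact sequences
$$0\to\langle\sigma\rangle\otimes\cO_{E_\sigma}\to\cT|_{E_\sigma}\to T_{E_\sigma}(-\log D_\sigma)\to0,$$
where $\langle\sigma\rangle$ is the complex span of $\sigma$. A vector $v\in\langle\sigma\rangle$ annihilates the differentials of regular functions. If the divisor of $h$ is supported on $E$, then $\dlog h(v)$ is the value of that divisor at $v$.
\item Suitable regular subdivisions give a log resolution $Y'\to Y$ that is the blow-up of an ideal cosupported on $E$. Its logarithmic cotangent bundle is the pullback of $\Omega^1_Y(\log E)$. If the relative interior of a new cone $\kappa$ lies in that of $\tau$, then $E_\kappa^\circ\to E_\tau^\circ$ is a Zariski locally trivial bundle with fiber $(\CC^*)^{\dim\tau-\dim\kappa}$.
\end{enumerate}
We compute the zeta functions on $Y'$ and collect the cones $\kappa$ according to $\tau$. As in \cite{BN}, this gives
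\begin{align}\label{eq toroidal}\begin{split}
Z^{\rm mot}_B(T)&=\LL^{-n}\sum_\tau\left[E_\tau^\circ\cap\mu^{-1}B\right](\LL-1)^{\dim\tau}S_\tau,\qquad S_\tau\coloneqq\sum_v\LL^{-\nu(v)}T^{N(v)},\\
Z^{\rm top}_B(s)&=\sum_\tau\chi\left(E_\tau^\circ\cap\mu^{-1}B\right)J_\tau,\qquad J_\tau\coloneqq\int_\tau e^{-\nu-sN}\quad(s>0).
\end{split}\end{align}
Here $v$ runs through the lattice points in the relative interior of $\tau$, and the measure is normalized by the lattice.

For $s_0\in\QQ$, we denote by $k(s_0)$ the largest dimension of a cone of $Y$ on which $\nu+s_0N$ vanishes identically.

\begin{proposition}\label{prop poles}
Let $Y$ be a toroidal model and let $M>0$ be divisible by the values of $N$ on the primitive ray generators. Then the following two expressions are polynomials:
$$Z^{\rm mot}_B(T)\prod_{s_0}\left(1-\LL^{Ms_0}T^M\right)^{k(s_0)}\qquad\text{and}\qquad Z^{\rm top}_B(s)\prod_{s_0}(s-s_0)^{k(s_0)}.$$
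\end{proposition}
\begin{proof}
Fix $\tau$ and $s_0$. Call a ray of $\tau$ {\em special} if $\nu+s_0N$ vanishes on it. Order the rays so that the special ones come last, and take the associated pulling triangulation. Thus each face $\sigma$ is triangulated by joining its first ray to the triangulations of the facets that do not contain this ray. No new rays appear. Moreover, every simplicial cone whose relative interior lies in that of $\sigma$ contains the first ray of $\sigma$.

Let $\kappa\neq0$ be a cone of the triangulation all of whose rays are special, and let $\sigma$ be the smallest face of $\tau$ containing it. The first ray of $\sigma$ lies in $\kappa$, so it is special. Hence all rays of $\sigma$ are special and $\dim\kappa\leq\dim\sigma\leq k(s_0)$. Consequently, every cone of the triangulation has at most $k(s_0)$ special rays.

A simplicial cone with primitive generators $v_i$ contributes to $S_\tau$ a polynomial divided by $\prod_i(1-\LL^{-\nu(v_i)}T^{N(v_i)})$. The $i$th factor divides $1-\LL^{Ms}T^M$ for $s=-\nu(v_i)/N(v_i)$. For distinct $s$, the latter elements are coprime in the factorial ring $\ZZ[\LL^{\pm1},T]$. Hence the denominator of $(1-\LL^{Ms_0}T^M)^{k(s_0)}S_\tau$ is coprime to $1-\LL^{Ms_0}T^M$. As this holds for each $s_0$, the first claim follows from \eqref{eq toroidal}. The second one follows in the same way, because a maximal simplicial cone contributes to $J_\tau$ a constant divided by $\prod_i(\nu(v_i)+sN(v_i))$.
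\end{proof}

\section{Bernstein--Sato roots from strata}\label{section roots}
In this section, $Y$ is a toroidal log canonical model. Our goal is the inequality $k(s_0)\leq\mult(s_0)$.

\subsection{The functional equation on the blow-up}\label{subsection chart}
The Bernstein--Sato polynomial on an open subset of $X$ divides $b_\fa$. We may therefore assume that $X$ is affine, that it carries a nowhere vanishing $n$-form $\omega$, and that $\fa=(g_1,\dots,g_r)$. Then $\widetilde X$ is closed in $X\times\PP^{r-1}$. We work over one standard chart, say
$$W\coloneqq X\times\CC^{r-1},\qquad y_l=g_l/g_1\ \text{ on }\widetilde X\cap W.$$
Until the end of the proof of Proposition~\ref{prop roots}, we replace $Y$, $E$, and $U$ by their parts over $W$. We put $e\coloneqq\dim W$ and $f\coloneqq g_1$. The morphism $\pi\colon Y\to W$ is projective, $K_Y+E$ is ample, and $f$ generates $\fa\cO_Y$.

We regard a section of $\Omega_U^j\otimes\pi^*\cD_W[s]$ as a differential operator from functions on $W$ to $j$-forms on $U$, depending polynomially on $s$. Let $\nabla\coloneqq d+s\dlog f\wedge$.

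\begin{lemma}\label{lemma green}
There exist $P\in H^0(W,\cD_W[s])$ and $R\in H^0(U,\Omega_U^{n-1}\otimes\pi^*\cD_W[s])$ such that
$$\omega\otimes\left(b_\fa(s)-fP\right)=\nabla\circ R.$$
\end{lemma}
\begin{proof}
Let $t_1,\dots,t_r$ be coordinates on $\CC^r$ and let $\delta$ be the delta function of the graph $\iota\colon X\to X\times\CC^r$ of $(g_1,\dots,g_r)$. Its annihilator is generated by the functions $t_l-g_l$ and the vector fields $\widetilde\xi\coloneqq\xi+\sum_l\xi(g_l)\partial_{t_l}$, where $\xi$ is a vector field on $X$. Give $t_l$ degree $1$ and $\partial_{t_l}$ degree $-1$. By the definition of $b_\fa$ in \cite{BMS}, there is an operator $Q$, all of whose terms have positive degree, such that $b_\fa(-\sum_l\partial_{t_l}t_l)-Q$ annihilates $\delta$.

We take transposes with respect to $\omega\wedge dt_1\wedge\dots\wedge dt_r$ and put $\theta\coloneqq\sum_lt_l\partial_{t_l}$. Then $b_\fa(\theta)-Q^*$ lies in the right ideal generated by the $t_l-g_l$ and the $\widetilde\xi^*$. For a function $\varphi$, we have $\iota^*(\widetilde\xi^*\varphi)\,\omega=-d(\iota^*\varphi\cdot\xi\ctr\omega)$. Hence there is a differential operator $R'$ with values in $\Omega_X^{n-1}$ such that
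$$\iota^*\left(b_\fa(\theta)\varphi-Q^*\varphi\right)\omega=d(R'\varphi)\qquad\text{for all }\varphi.$$
On $\{t_1\neq0\}$, we use the coordinates $t\coloneqq t_1$ and $y_l=t_l/t_1$. Then $\theta=t\partial_t$, and
$$\partial_{t_1}=t^{-1}\Big(\theta-\sum_{l\geq2}y_l\partial_{y_l}\Big),\qquad\partial_{t_l}=t^{-1}\partial_{y_l}\quad(l\geq2).$$
Transposition preserves degrees, so $Q^*=\sum_{j\geq1}t^jP_j(\theta)$ with $P_j\in H^0(W,\cD_W[s])$. Now insert $\varphi=t^s\psi$, where $\psi$ is a function on $W$, and divide by $f^s$. This gives the claim with $P=\sum_jf^{j-1}P_j$.
\end{proof}

\subsection{A vanishing theorem}
The operator $R$ may have poles of high order along $E$. In order to take residues, we have to remove them. For this purpose, consider the sheaves
$$\cN^{-j}\coloneqq\Omega_Y^{n-j}(\log E)\left(-K_{Y/X}-E\right)\otimes_{\cO_Y}\pi^*\cD_W[s],\qquad0\leq j\leq n.$$
Since $K_{Y/X}+E$ is a Cartier divisor supported on $E$, composition with $\nabla$ makes $\cN$ a complex of sheaves of $\CC[s]$-modules. The same holds for $f^\ell\cN$ with $\ell\in\ZZ$. Logarithmic vector fields preserve the ideal of $E_\sigma$, so we also obtain quotient complexes $\cN_\sigma\coloneqq\cN|_{E_\sigma}$. Contraction with $\omega$ identifies $\cN^{-j}$ with $\wedge^j\cT\otimes\pi^*\cD_W[s]$.

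Give $s$ order one, and let $F_\ell\cN^{-j}$ consist of the operators of order at most $\ell-j$. This defines an exhaustive filtration by subcomplexes with $F_{-1}=0$. We filter $f^\ell\cN$ and $\cN_\sigma$ in the same way. Put $\mathcal A\coloneqq T^*W\times\CC$, with points $(\xi,s)$. The graded complex $\gr\cN$ is the direct image on $Y$ of the Koszul complex of the section
\begin{equation}\label{eq section}
\pi^*\xi+s\dlog f
\end{equation}
of the pullback of $\Omega^1_Y(\log E)$ to $Y\times_W\mathcal A$.

We use the following form of the Akizuki--Nakano theorem \cite{AMPW}. Let $V$ be smooth and projective, $D$ an SNC divisor, and $H$ an ample $\QQ$-divisor whose fractional part is supported on $D$. Then
\begin{equation}\label{eq AN}
H^q\left(V,\Omega_V^a(\log D)\left(\lceil H\rceil-D\right)\right)=0\qquad\text{for }q+a>\dim V.
\end{equation}

\begin{lemma}\label{lemma AN}
Let $\sigma$ be any cone, and let $\omega_{E_\sigma}$ be the dualizing sheaf of $E_\sigma$. Then
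$$H^q\left(E_\sigma,\Omega^j_Y(\log E)\otimes\omega_{E_\sigma}\right)=0\qquad\text{for }q+j>n.$$
\end{lemma}
\begin{proof}
We first note that \eqref{eq AN} remains true if $V$ is only projective over $W$. Embed $W$ in an affine space, and let $H_\infty$ be the hyperplane section at infinity of its projective closure $\overline W$. Embed $V$ in $W\times\PP^m$ by a multiple of $H$, take the closure over $\overline W$, and resolve by blow-ups over $H_\infty$. We obtain a smooth projective $\overline V$ such that $\overline V\setminus(V\setminus D)$ is SNC and $H$ extends to an ample $\QQ$-divisor $\overline H$. Now apply \eqref{eq AN} to $\overline H+\ell H_\infty$ and pass to the direct limit over $\ell$.

Let $\phi\colon V\to E_\sigma$ be a toroidal resolution as in (T4), with boundary $D$. There is an effective divisor $D'$ supported on $D$ such that $-D'$ is $\phi$-ample. By (T3), $K_V+D$ is the pullback of $K_Y+E$. Hence $H=K_V+D-\varepsilon D'$ is ample for small rational $\varepsilon>0$, and $\lceil H\rceil=K_V+D$. Since $R\phi_*\omega_V=\omega_{E_\sigma}$, we get
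$$H^q\left(E_\sigma,\Omega^a_{E_\sigma}(\log D_\sigma)\otimes\omega_{E_\sigma}\right)=0\qquad\text{for }q+a>n-\dim\sigma.$$
Again by (T3), $\Omega_Y^j(\log E)|_{E_\sigma}$ has a filtration whose quotients are sums of copies of $\Omega^a_{E_\sigma}(\log D_\sigma)$ with $a\geq j-\dim\sigma$. The lemma follows.
\end{proof}

\begin{proposition}\label{prop vanishing}
The following hypercohomology groups vanish:
\begin{enumerate}[(i)]
\item $\HH^i(Y,\gr\cN_\sigma)$ for $\sigma\neq0$ and $i<1-\dim\sigma$;
\item $\HH^i(Y,\gr(\cN/f\cN))$ for $i<0$.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $G_\sigma$ be the derived direct image on $\mathcal A$ of the Koszul complex of \eqref{eq section} on $E_\sigma\times_W\mathcal A$. Let $G$ be the cone of multiplication by $f$ on $G_0$. These are bounded complexes with coherent cohomology. Since $\mathcal A$ is affine, we have to show that $G_\sigma$ has cohomology only in degrees $\geq1-\dim\sigma$ for $\sigma\neq0$, and $G$ only in degrees $\geq0$.

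We claim that these complexes have supports of dimension at most $e$. Suppose that \eqref{eq section} vanishes at $(y,\xi,s)$, where $y\in E_\tau^\circ$ and $\tau\neq0$. Pairing with a ray generator $v$ of $\tau$ gives $sN(v)=0$, so $s=0$. Then $\xi$ annihilates $d\pi(T_yE_\tau^\circ)$. Thus the tautological one-form of $T^*W$ pulls back to zero on every smooth subvariety consisting of such pairs $(y,\xi)$. Their image in $T^*W$ is therefore isotropic, and the claim follows.

Let $\DD$ denote Grothendieck duality on $\mathcal A$, with dualizing complex $\omega_{\mathcal A}[\dim\mathcal A]$. The variety $E_\sigma\times_W\mathcal A$ is Cohen--Macaulay of dimension $n-\dim\sigma+e+1$. Up to a line bundle from $W$, the dual of the term $\wedge^j\cT[j]$ on it is the pullback of
$$\Omega_Y^j(\log E)\otimes\omega_{E_\sigma}\left[n-\dim\sigma+e+1-j\right].$$
Duality commutes with proper direct images. By Lemma~\ref{lemma AN} and flat base change, $\DD G_\sigma$ thus has cohomology only in degrees $\leq\dim\sigma-e-1$. The case $\sigma=0$ shows that $\DD G$ has cohomology only in degrees $\leq-e$.

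The dual of a coherent sheaf whose support has dimension at most $e$ lies in degrees $\geq-e$. Hence a complex with such a support lies in degrees $\geq-c-e$ as soon as its dual lies in degrees $\leq c$. Both statements follow.
\end{proof}

Let $\mathcal C$ be one of our filtered complexes, and suppose that $\HH^{i-1}(Y,\gr\mathcal C)=0$. Cohomology commutes with direct limits, so the long exact sequences show that
\begin{equation}\label{eq strict}
\HH^{i-1}(Y,\mathcal C)=0\qquad\text{and}\qquad\HH^i(Y,F_\ell\mathcal C)\hookrightarrow\HH^i(Y,\mathcal C)\ \text{ for all }\ell.
\end{equation}

\begin{corollary}\label{cor relation}
The equality $b_\fa(s)\,[\omega\otimes1]=[f\omega\otimes P]$ holds in $\HH^0(Y,\cN)$.
\end{corollary}
\begin{proof}
For large $\ell$, the operator $R$ of Lemma~\ref{lemma green} is a global section of $f^{-\ell}\cN^{-1}$. So the equality holds in $\HH^0(Y,f^{-\ell}\cN)$. The graded complex of $f^{-j-1}\cN/f^{-j}\cN$ is isomorphic to $\gr(\cN/f\cN)$ for every $j$. By Proposition~\ref{prop vanishing}(ii) and \eqref{eq strict}, these quotients have vanishing $\HH^{-1}$. Hence $\HH^0(Y,\cN)\to\HH^0(Y,f^{-\ell}\cN)$ is injective.
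\end{proof}

\subsection{Multiplicities}\label{subsection mult}
We now restrict the relation of Corollary~\ref{cor relation} to the strata that belong to the faces of a single cone.

\begin{proposition}\label{prop roots}
Let $\tau$ be a cone of dimension $k$ of a toroidal log canonical model. If $\nu+s_0N$ vanishes on $\tau$, then $(s-s_0)^k$ divides $b_\fa(s)$.
\end{proposition}
\begin{proof}
We may assume that $k\geq1$. Choose the chart $W$ so that it meets the image of $E_\tau^\circ$, and put $z\coloneqq s-s_0$. The non-zero faces $\sigma$ of $\tau$ correspond to the faces $\sigma\cap\Pi$ of the polytope $\Pi\coloneqq\tau\cap\{N=1\}$. Orient these faces, the vertices positively. The restriction maps, multiplied by the incidence signs, give a double complex
$$\bigoplus_{\dim\sigma=1}\cN_\sigma\longrightarrow\bigoplus_{\dim\sigma=2}\cN_\sigma\longrightarrow\dots\longrightarrow\cN_\tau,$$
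where $\sigma$ runs through the faces of $\tau$ and $\cN_\sigma$ sits in column $\dim\sigma-1$. Let $\cK$ be its total complex. Restriction to column $0$ is a morphism $\cN\to\cK$ that vanishes on $f\cN$. Denote by $\beta_0$ the image of $\omega\otimes1$. By Corollary~\ref{cor relation}, $b_\fa(s)$ annihilates $[\beta_0]\in\HH^0(Y,\cK)$. We will show that the annihilator of $[\beta_0]$ in $\CC[s]$ is $(z^k)$.

By (T3), every $v\in\wedge^j\langle\sigma\rangle$ gives a global section $(v\ctr\omega)\otimes1$ of $\cN_\sigma^{-j}$, which we denote by $v\ctr\omega$. Let $\partial$ be contraction with $N$ on the exterior algebra of $\langle\sigma\rangle$. Then
\begin{equation}\label{eq koszul}
\nabla\circ(v\ctr\omega)=z\,(\partial v)\ctr\omega\qquad\text{in }\cN_\sigma.
\end{equation}
To see this, take a toric chart, extend $v$ to an invariant polyvector field, and write $\omega=h\omega_0$ with $\omega_0$ invariant. For local coordinates $w_a$ on $W$, the left-hand side is
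$$(\dlog h+s\dlog f)\wedge(v\ctr\omega)\otimes1+\sum_adw_a\wedge(v\ctr\omega)\otimes\partial_{w_a}.$$
For any one-form $\eta$, we have $\eta\wedge(v\ctr\omega)=(\eta\ctr v)\ctr\omega$. Along $E_\sigma$, the forms $dw_a$ vanish on $\langle\sigma\rangle$, and $\dlog h+s\dlog f$ restricts to $\nu+sN=zN$. This proves \eqref{eq koszul}.

For a face $\sigma$ of dimension $d+1$, triangulate $\sigma\cap\Pi$ and put
$$v_\sigma\coloneqq\sum v_0\wedge\dots\wedge v_d\in\wedge^{d+1}\langle\sigma\rangle,$$
where the sum runs over the positively oriented maximal simplices $(v_0,\dots,v_d)$. This element measures the volume of $\sigma\cap\Pi$. So it is non-zero and does not depend on the triangulation. Since $N(v_i)=1$, the operator $\partial$ acts on each summand as the simplicial boundary. Hence $\partial v_\sigma=1$ if $d=0$. If $d>0$, then $\partial v_\sigma$ is the sum of the $v_{\sigma'}$ over the facets $\sigma'$ of $\sigma$, with the incidence signs.

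For $0\leq d<k$, consider the following sections of column $d$:
$$\alpha_d\coloneqq\left(v_\sigma\ctr\omega\right)_{\dim\sigma=d+1},\qquad\beta_d\coloneqq\left((\partial v_\sigma)\ctr\omega\right)_{\dim\sigma=d+1}.$$
They have total degrees $-1$ and $0$, and the notation $\beta_0$ agrees with the earlier one. Put $\beta_k\coloneqq0$. The horizontal differential of $\alpha_d$ is $\beta_{d+1}$. By \eqref{eq koszul}, its vertical differential is $z\beta_d$. The $\beta_d$ are cocycles for both differentials. We obtain $z[\beta_d]=\pm[\beta_{d+1}]$, and therefore
$$z^{k-1}[\beta_0]=\pm[\beta_{k-1}],\qquad z^k[\beta_0]=0.$$

It remains to show that $[\beta_{k-1}]\neq0$. Since $\partial v_\tau\neq0$, the section $\beta_{k-1}$ of $F_{k-1}\cN_\tau^{1-k}$ is non-zero. The complex $F_{k-1}\cN_\tau$ has no terms in degrees below $1-k$. So $\beta_{k-1}$ has a non-zero class in $\HH^{1-k}(Y,F_{k-1}\cN_\tau)$. By Proposition~\ref{prop vanishing}(i) and \eqref{eq strict}, its class in $\HH^{1-k}(Y,\cN_\tau)$ is non-zero as well.

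Finally, the last column is a subcomplex of $\cK$. The quotient is an iterated extension of the complexes $\cN_\sigma[1-\dim\sigma]$ for the proper non-zero faces $\sigma$. Their $\HH^{-1}$ is $\HH^{-\dim\sigma}(Y,\cN_\sigma)$, which vanishes by Proposition~\ref{prop vanishing}(i) and \eqref{eq strict}. Hence $\HH^{1-k}(Y,\cN_\tau)$ injects into $\HH^0(Y,\cK)$.
\end{proof}

\begin{theorem}\label{thm main}
Assume that $\fa$ has a toroidal log canonical model, and let $B\subseteq X$ be locally closed. Then $b_\fa(s)Z^{\rm top}_B(s)\in\QQ[s]$, and for every sufficiently divisible $M>0$,
$$Z^{\rm mot}_B(T)\cdot\prod_{s_0}\left(1-\LL^{Ms_0}T^M\right)^{\mult(s_0)}\in\mathcal M[T].$$
\end{theorem}
\begin{proof}
Proposition~\ref{prop roots} gives $k(s_0)\leq\mult(s_0)$ for all $s_0$. Now apply Proposition~\ref{prop poles}.
\end{proof}

\begin{remark}
The hypothesis passes to open subsets of $X$. For $B=\{x\}$, the theorem thus holds with the local Bernstein--Sato polynomial at $x$ in place of $b_\fa$.
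\end{remark}

\section{Arrangements and sch\"on very affine varieties}\label{section applications}
In this section, we give a criterion for the existence of a toroidal log canonical model and verify it for two classes of ideals.

\subsection{The logarithmic Gauss map}
We need the following logarithmic version of the Lipman--Zariski conjecture.

\begin{theorem}[\cite{Bergner}]\label{thm bergner}
Let $Y$ be a normal variety and $E$ a reduced divisor such that $(Y,E)$ is log canonical. If the reflexive sheaf of one-forms with logarithmic poles along $E$ is locally free, then $(Y,E)$ is locally analytically isomorphic to a toric variety with its toric boundary.
\end{theorem}

\begin{proposition}\label{prop gauss}
Let $Y'$ be a log resolution of $\fa$ with boundary $E'$. Assume that $\widetilde X$ is covered by affine open subsets $X'$ with the following property: over $X'$, the bundle $\Omega^1_{Y'}(\log E')$ is generated by the forms $dw$ with $w\in\cO(X')$ and the forms $\dlog u$ with $u\in\cO(X'\cap U)^*$. Then $\fa$ has a toroidal log canonical model.
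\end{proposition}
\begin{proof}
Choose algebra generators $w_1,\dots,w_c$ of $\cO(X')$ and units $u_1,\dots,u_p$ such that the $dw_a$ and $\dlog u_j$ generate. Over $X'$, these forms embed $T_{Y'}(-\log E')$ as a subbundle of $\cO^c\oplus\cO^p$. They define a proper morphism
$$\gamma\colon Y'|_{X'}\to X'\times\operatorname{Gr}(n,c+p),$$
the {\em logarithmic Gauss map}. The Pl\"ucker bundle pulls back to $\cO(K_{Y'}+E')$. Hence the Stein factorization of $\gamma$ is the relative Proj of the section algebra of this line bundle. In particular, these factorizations glue to a birational morphism $\phi\colon Y'\to Y$ onto a model $Y$.

Let $\mathcal Q$ be the pullback to $Y|_{X'}$ of the dual of the tautological subbundle. It agrees with the sheaf of logarithmic one-forms wherever $\phi$ is an isomorphism, hence outside a subset of codimension at least two. So the reflexive sheaf of logarithmic one-forms on $Y$ is $\mathcal Q$, which is locally free. It also follows that $K_Y+E$ is Cartier and ample over $\widetilde X$, and that $K_{Y'}+E'=\phi^*(K_Y+E)$. Thus $(Y,E)$ is log canonical, and Theorem~\ref{thm bergner} applies.

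We still have to exclude self-intersections. The analytic branches of $E$ at a point are normal, and they correspond to the rays of the cone $\sigma$ of the local toric model. The divisor of each $u_j$ defines a linear function on $\langle\sigma\rangle$. Our forms generate $\mathcal Q$, and the $dw_a$ vanish on $\langle\sigma\rangle$. So these linear functions embed $\langle\sigma\rangle$ in $\CC^p$. Hence $(u_1,\dots,u_p)$ has distinct vectors of orders along distinct branches. Two branches at a point therefore never belong to the same irreducible component of $E$.
\end{proof}

\subsection{Arrangements of subvarieties}
Let $L_1,\dots,L_q$ be an arrangement of subvarieties of $X$, with ideals $I_1,\dots,I_q$. For $J\neq\emptyset$, put $L_J\coloneqq\bigcap_{l\in J}L_l$. An {\em edge} is a connected component of a non-empty $L_J$.

\begin{theorem}\label{thm arrangement}
Let $A\subseteq\ZZ_{>0}^q$ be finite and non-empty. Then $\fa=\sum_{m\in A}I_1^{m_1}\cdots I_q^{m_q}$ has a toroidal log canonical model. Hence the conclusion of Theorem~\ref{thm main} holds for~$\fa$.
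\end{theorem}
\begin{proof}
We may assume that $X$ is affine and that all $L_J$ are connected. Let $Y''$ be the closure of $U$ in $\prod_L\Bl_LX$, where $L$ runs through all edges. This is the wonderful model of \cite{DCP} and \cite[Theorems 1.2 and 1.3]{Li}. It is smooth, and it is obtained by blowing up the edges in order of increasing dimension. Its boundary $E''$ is SNC and has one component $E_L$ for each edge. The order of the ideal $I_L$ along $E_{L'}$ is $1$ if $L'\subseteq L$, and $0$ otherwise.

Fix $y\in Y''$, and let $g_l\in I_l$ generate $I_l\cO_{Y''}$ at $y$. We claim that the forms
\begin{equation}\label{eq forms}
\dlog g_l\qquad\text{and}\qquad d(g/g_l),\quad g\in I_l,\quad 1\leq l\leq q,
\end{equation}
generate $\Omega^1_{Y''}(\log E'')$ at $y$. Let $\mathcal F$ be the submodule that they generate. It contains $dg/g_l$ for all $g\in I_l$, as well as the differentials of all functions on $X$.

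Let $L$ be an edge. The ideal $I_L=\sum_{L_l\supseteq L}I_l$ is invertible on $Y''$. At $y$, it is thus generated by one of the $g_l$ with $L_l\supseteq L$, which we call $g_L$. For $L_l\supseteq L$ and $g\in I_l$, we have $dg/g_L=(g_l/g_L)\,dg/g_l\in\mathcal F$. It follows that $d(g/g_L)\in\mathcal F$ for all $g\in I_L$. Together with the functions on $X$, the quotients $g/g_L$ generate the coordinate ring of a chart of $\Bl_LX$. Since $Y''$ is closed in the product of the blow-ups, $\mathcal F$ contains all regular one-forms. Finally, consider the edges $L$ with $y\in E_L$. The residues of the corresponding forms $\dlog g_L$ along these divisors form a unitriangular matrix. This proves the claim.

On $Y''$, the ideal $\fa$ is a sum of ideals of boundary divisors. A toroidal modification $Y'\to Y''$ therefore gives a log resolution of $\fa$, whose logarithmic cotangent bundle is pulled back from $Y''$. Each $I_l$ is a factor of $\fa$, so it becomes invertible on $\widetilde X$. Hence $\widetilde X$ is covered by affine open sets $X'$ on which each $I_l$ is generated by a single $g_l\in I_l$. There, the functions $g/g_l$ are regular, and the $g_l$ are units on $X'\cap U$. By the claim, Proposition~\ref{prop gauss} applies.
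\end{proof}

Now let the $L_l$ be linear subspaces of $X=\CC^n$. For an edge $L$, put $J_L\coloneqq\{l\mid L_l\supseteq L\}$. We call $L$ {\em indecomposable} if there is no partition of $J_L$ into non-empty sets $J,J'$ with $L_J+L_{J'}=\CC^n$.

\begin{theorem}\label{thm nd}
Let $\fa=I_1^{m_1}\cdots I_q^{m_q}$ for an arrangement of linear subspaces, with all $m_l>0$. For every indecomposable edge $L$, the number
$$-\frac{\codim L}{\sum_{l\in J_L}m_l}$$
is a root of $b_\fa$.
\end{theorem}
\begin{proof}
In this case $Y''$ is already a log resolution, and $\widetilde X$ is the closure of $U$ in $\CC^n\times\prod_l\PP(\CC^n/L_l)$. The number in the statement is the value of $-\nu/N$ for the divisor $E_L$. By Proposition~\ref{prop roots}, it suffices to show that the Gauss map $\gamma$ does not contract $E_L$. We define $\gamma$ using linear forms $g_l\in I_l$ as the units.

A general point $y\in E_L$ consists of a general point of $L$ and the normal direction of a general vector $x\in\CC^n$. The logarithmic tangent vectors at $y$ that are killed by $d\mu$ are identified with the tangent vectors $x'$ to $\CC^n/L$ at $x$. Such a vector maps to zero in $\widetilde X$ if and only if $x'\equiv c_lx$ modulo $L_l$ for some $c_l\in\CC$ and all $l\in J_L$. In that case $\dlog g_l(x')=c_l$. Hence $\gamma(y)$ determines the vector space
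$$V_x\coloneqq\left\{c\in\CC^{J_L}\mid\text{there is }x'\text{ with }x'\equiv c_lx\bmod L_l\text{ for all }l\in J_L\right\}.$$
Note that $V_x$ contains $(1,\dots,1)$.

Suppose that $\gamma$ contracts $E_L$. Then a nearby point $y'\neq y$ of $E_L$ has the same image. Its normal direction $x'$ satisfies $x'\equiv c_lx$ modulo $L_l$, where the $c_l$ are non-zero and not all equal. Coordinatewise multiplication by $c$ maps $V_{x'}$ to $V_x$. Since $V_{x'}=V_x$, this space is stable under multiplication by $c$. So it contains the indicator vector of a level set $J$ of $c$. Put $J'\coloneqq J_L\setminus J$. We obtain $x''\in L_{J'}$ with $x-x''\in L_J$. As $x$ is general and there are finitely many partitions, $L$ is decomposable. This is a contradiction.
\end{proof}

\begin{example}
Let $\Gamma$ be a $2$-connected simple graph with $v$ vertices and $q$ edges. Each edge $ij$ gives a diagonal $\{x_i=x_j\}$ in $(\CC^c)^v$. The small diagonal is indecomposable, because the graphic matroid of $\Gamma$ is connected. Hence $-c(v-1)/q$ is a root of the Bernstein--Sato polynomial of the product of the $q$ ideals. For $c=1$, this is the $n/d$-conjecture for graphic arrangements.
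\end{example}

\subsection{Sch\"on varieties}
A closed subvariety of a torus is {\em sch\"on} if all of its initial degenerations are smooth. For the relation between the tropical compactifications of such varieties and log canonical models, we refer to \cite{Tev,HKT}.

\begin{theorem}\label{thm schoen}
Let $X\subseteq\CC^p$ be a smooth closed subvariety such that $X\cap(\CC^*)^p$ is non-empty and sch\"on. Let $A\subseteq\ZZ_{>0}^p$ be finite and non-empty. Then the ideal $\fa=(t^m\mid m\in A)\cO_X$ has a toroidal log canonical model. Hence the conclusion of Theorem~\ref{thm main} holds for $\fa$.
\end{theorem}
\begin{proof}
Here $U=X\cap(\CC^*)^p$. We take the resolution used in \cite[proof of Theorem 4.4]{SV}. Choose a regular fan with support $\Trop(U)$ such that $\Trop(U)\cap\RR_{\geq0}^p$ is the support of a subfan $\Sigma$. We may assume that $\min_{m\in A}\langle m,\cdot\rangle$ is linear on each cone. Let $Y'$ be the closure of $U$ in the toric variety of $\Sigma$. It is proper over $X$ by the valuative criterion, and $\fa\cO_{Y'}$ is invertible.

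By \cite{LQ}, every fan supported on the tropical variety of a sch\"on variety has a smooth multiplication map. Thus $Y'$ is smooth and transversal to all torus orbits. It is therefore a log resolution, and its logarithmic cotangent bundle is generated by $\dlog t_1,\dots,\dlog t_p$; see \cite{Huh} and \cite[proof of Lemma 3.1]{SV}. We conclude by Proposition~\ref{prop gauss}.
\end{proof}

\section{Example: Three subspaces of codimension two}\label{section example}
We close with an arrangement for which the poles can be computed by hand. On $\CC^5$, let
$$\fa=(x_1,x_2)^{m_1}\,(x_3,x_4)^{m_2}\,(x_5,x_1+x_3)^{m_3},\qquad d\coloneqq m_1+m_2+m_3.$$
Any two of the three subspaces meet transversally in a line, and all three meet in the origin. The indecomposable edges are the three subspaces and the origin.

We obtain a log resolution by blowing up the origin and then the strict transforms of the subspaces. The first exceptional divisor $\PP^4$ contains three planes, any two of which meet in one point. Each plane minus its two special points has Euler characteristic $1$, and the complement of the planes has Euler characteristic $-1$. The remaining blow-ups have fiber $\PP^1$ over a point on exactly one plane, and fiber $\PP^1\times\PP^1$ over a special point. With $a_l\coloneqq m_ls+2$, this gives
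$$Z^{\rm top}_{\{0\}}(s)=\frac1{ds+5}\left(-1+\sum_l\frac2{a_l}+\sum_{l<l'}\frac4{a_la_{l'}}\right).$$

For $m=(2,1,1)$, we find
$$Z^{\rm top}_{\{0\}}(s)=\frac1{4s+5}\left(-1+\frac5{s+1}+\frac4{(s+2)^2}\right).$$
The second factor takes the value $-125/9$ at $s=-5/4$. By Theorem~\ref{thm arrangement}, the polynomial $(s+1)(s+5/4)(s+2)^2$ divides $b_\fa$. The pole $-5/4$ comes from the divisor over the origin. This divisor is contracted in $\widetilde X$, where it maps into $(\PP^1)^3$.

By a theorem of Musta\c{t}\u{a} \cite{Mus}, the function $F=\sum_ly_lg_l$ formed from generators of $\fa$ and new variables $y_l$ satisfies $b_F=(s+1)b_\fa$. In our example, the log canonical threshold of $\fa$ is $1$, so the hypersurface $\{F=0\}$ defines a log canonical pair. Its log canonical modification is the identity and does not detect the root $-5/4$. This is the reason for taking log canonical models over the blow-up.

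Finally, for $m=(4,5,1)$, both $ds+5$ and $a_1$ vanish at $s=-1/2$. The coefficient $2+4/a_2+4/a_3$ of $1/a_1$ takes the value $-10/3$ there. So $-1/2$ is a double pole, although the log canonical threshold is $2/5$. We conclude that $(s+1/2)^2$ divides~$b_\fa$.

\end{document}
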